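\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PR}{\mathbb P}
\newcommand{\AF}{\mathbb A}
\newcommand{\Le}{\mathbb L}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\uno}{\mathbf 1}
\newcommand{\bcE}{\mathscr E}
\newcommand{\bcH}{\mathscr H}
\newcommand{\bcK}{\mathscr K}
\newcommand{\bcL}{\mathscr L}
\newcommand{\bcO}{\mathscr O}
\newcommand{\bcP}{\mathscr P}
\newcommand{\bcY}{\mathscr Y}
\newcommand{\goh}{\mathfrak h}
\newcommand{\got}{\mathfrak t}
\newcommand{\DM}{{\sf DM}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\iHom}{\underline{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\add}{{\rm add}}
\newcommand{\ord}{{\rm ord}}
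\newcommand{\dv}{{\rm div}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\ptr}{\pi_2^{\rm tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\em Proof}.}{\hfill$\square$\par\medskip}

\begin{document}

\title[Kimura's relation modulo a hyperplane class]
{\bf Kimura's relation modulo a hyperplane class and Bloch's conjecture for correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent Let $X$ be a nonsingular projective complex variety of dimension $d$ with an ample class $h$. Assuming the Lefschetz standard conjecture, we prove that for large $n$ the cycle $\sum_\sigma \sgn(\sigma)^{d-1}\Gamma_\sigma$, summed over the permutations of the factors of $X^n$, lies in the ideal of $CH^*(X^{2n})$ generated by the pull-backs of $h$. Hence a motive annihilated by $h$ is finite-dimensional. Under the same assumption, the motive of an arbitrary surface is finite-dimensional if and only if one explicit $1$-cycle is smash-nilpotent, and a correspondence on a regular surface which kills the holomorphic $2$-forms is nilpotent on $0$-cycles of degree zero as soon as it and its transpose are constant along the components of one ample curve. The proof uses the Langlands correspondence for function fields.
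\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find out how much of Bloch's conjecture on the action of correspondences on $0$-cycles follows from the existence of algebraic cycles alone. We show that, if the Lefschetz standard conjecture holds, the remaining obstruction is concentrated on a single ample divisor, which we are free to choose.

Bloch's conjecture predicts that a correspondence on a surface which kills the holomorphic $2$-forms also kills the Albanese kernel. For symplectomorphisms of $K3$-surfaces it was first verified in special families, such as the intersections of a quadric and a cubic studied by Guletski\u\i\ and Tikhomirov, \cite{GT}. It was then proved for finite order by Voisin and Huybrechts, \cite{VoisinInv}, \cite{Huybrechts}, and for any order by Chen and Li, \cite{ChenLi}. A proof for the diagonal of a surface with $p_g=0$ is given in the preprint \cite{OpenAI}. For general correspondences, the conjecture follows up to nilpotence from the finite-dimensionality conjecture of Kimura and O'Sullivan, \cite{Kimura}, see also \cite{GP}. For $K3$-surfaces, the cases of finite-dimensionality in the literature are special families, see \cite{FloccariFu}.

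It is well known that the standard conjectures together with the Bloch-Beilinson conjectures imply finite-dimensionality, \cite{Andre}. There the rational equivalences are supplied by the second hypothesis. The earlier result closest to ours is due to Voisin, \cite{VoisinCI}. Assuming the Lefschetz standard conjecture, she derives the generalized Bloch conjecture from the generalized Hodge conjecture for general complete intersections. Her argument needs the variety to move in a large linear system. We put no condition on the variety.

Let $X$ be nonsingular projective of dimension $d$, let $h$ be an ample class, and let $h_1,\dots,h_{2n}$ be its pull-backs to $X^n\times X^n$. Our main result (Theorem \ref{main}) says that the Lefschetz standard conjecture implies, for large $n$, a rational equivalence
$$
\sum_{\sigma\in\mathfrak S_n}\sgn(\sigma)^{d-1}\,\Gamma_\sigma\;=\;h_1\cdot\gamma_1+\dots+h_{2n}\cdot\gamma_{2n}\; .
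$$
Under the same hypothesis we draw three consequences. Summands of the motive of $X$ annihilated by $h$ are finite-dimensional, and so is the whole motive if $h$ is part of an $\mathfrak{sl}_2$-triple of correspondences (Theorem \ref{killed} and Corollary \ref{triple}). The motive of any surface $S$ is finite-dimensional if and only if one explicit $1$-cycle on $S\times S$ is smash-nilpotent (Theorem \ref{surfaces}). On a regular surface, Bloch's conjecture holds up to nilpotence for every correspondence which, together with its transpose, satisfies it along one ample curve (Theorem \ref{onecurve}). The last condition is empty when the curve has rational components, and such a curve exists on every $K3$-surface. Reduction to a curve is also the method of \cite{GT}, and it is pursued in another direction in \cite{GZ}.

These results are conditional, and we do not prove the standard conjecture. It enters at one place only, Lemma \ref{splitting}. In particular, all of them follow from the Hodge conjecture.

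The first part of the paper is unconditional. Godement and Jacquet prove that twisted automorphic $L$-functions over a function field are polynomials by summing over linear spaces of matrices, \cite{GJ}. Such a summation makes sense for motives. By Lafforgue's theorem, the symmetric powers of an irreducible local system of geometric origin occur in the cohomology of varieties to which it applies (Proposition \ref{hecke}). The geometry here is borrowed from the work of Deligne, Drinfeld, Laumon, and Frenkel, Gaitsgory and Vilonen on the geometric Langlands correspondence, see \cite{FGV}. In the second part we lift this occurrence to motives, combining weights with Kimura's nilpotence theorem in the manner of Wildeshaus, \cite{Wildeshaus}. We then remove the twist by a degeneration, an idea which appears in this subject in Ayoub's work, \cite{AyoubCons}, and control what remains by Voisin's spreading argument, \cite{VoisinCI}.

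\section{Notation and terminology}

Varieties are complex unless another field is named, and Chow groups have rational coefficients. We write $\goh(X)$ for the Chow motive of $X$ and $\Le$ for the Lefschetz motive. For a nonsingular variety $X$ of dimension $d$ put
$$
\kappa_n=\sum_{\sigma\in\mathfrak S_n}\sgn(\sigma)^{d-1}\,\Gamma_\sigma\in CH^{nd}(X^n\times X^n)\; ,
$$
where $\Gamma_\sigma$ is the graph of the permutation $\sigma$ of the factors.

A Chow motive is even if one of its exterior powers vanishes, odd if one of its symmetric powers vanishes, and finite-dimensional if it is the sum of an even and an odd motive. Homologically trivial endomorphisms of a finite-dimensional motive are nilpotent, \cite{Kimura}. A cycle is smash-nilpotent if one of its external powers $z\times\dots\times z$ is zero. Such cycles are stable under sums, external products with arbitrary cycles, and the action of correspondences. They include the algebraically trivial cycles, \cite{Voevodsky}, \cite{VoisinRemarks}, and the morphisms from an even to an odd motive, \cite{Kimura}. A smash-nilpotent endomorphism is nilpotent.

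Extension of the ground field is injective on Chow groups. A very general fibre of a family is obtained from a model of the generic fibre by such an extension. Together with specialization, \cite[Section 20.3]{Fulton}, this gives the following principle.

\medskip

\begin{itemize}
\item[(S)] {\it If a cycle class on a scheme smooth over $\AF^1$ vanishes on uncountably many closed fibres, then it vanishes on all of them.}
\end{itemize}

\medskip

For a variety $S$ with structural morphism $p$, let $\DM(S)$ be the category of constructible Beilinson motives over $S$, \cite{CD}, and put $\Gamma_c(S,A)=p_!A$. These categories have the six operations, and the Betti realization commutes with them, \cite{AyoubBetti}. An object whose stalks at all closed points vanish is zero. Indeed, it descends to a countable field, every point of the model lies under a complex point, and field extensions are conservative. So, by base change, $\Gamma_c(S,A)=0$ if $\Gamma_c$ of $A$ vanishes on every closed fibre of some morphism $S\to S'$.

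We use the weight structure of \cite{Hebert} and \cite{Bondarko}. Objects of weight $0$ are called pure, and over a point they are the Chow motives. If $Z$ is nonsingular and $\pi:Z\to S$ is proper, then $\pi_*\uno$ is pure. The functors $f^*$, $f_!$ preserve weights $\leq0$, and $f_*$, $f^!$ preserve weights $\geq0$. If $A$ has weights $\leq0$ and $A'$ has weights $\geq0$, then $\iHom(A,A')$ has weights $\geq0$ and $\Hom(A,A'[1])=0$. An object of weights $\geq0$ admits a {\it pure cover}, that is, a morphism from a pure object whose cone has weights $\geq1$. Over a point, tensor products add weights, and if $A$ has weights $\geq w$ then the Betti cohomology group $H^0(A)$ is a mixed Hodge structure of weights $\geq w$, \cite{Huber}.

We fix an isomorphism $\Ql\simeq\CC$. Given finitely many varieties, morphisms and $\Ql$-complexes of geometric origin, a {\it reduction} is obtained by spreading them over a finitely generated ring and passing to a sufficiently general closed point. It respects the operations on the given complexes, and it preserves perversity, simplicity and non-isomorphy. The simple perverse sheaves become pure sheaves defined over a finite field. See \cite[Sections 6.1 and 6.2]{BBD}.

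Finally, here is our assumption.

\medskip

\begin{itemize}
\item[(B)] {\it The Lefschetz standard conjecture holds for all nonsingular projective complex varieties.}
\end{itemize}

\medskip

\noindent It implies that homological motives over $\CC$ form a semisimple abelian category, see \cite[Chapters 5 and 6]{Andre}. Hence an algebraic class lying in the image of a correspondence is the image of an algebraic class. This is the only consequence of (B) that we need.

\section{Hecke modifications}
\label{s-hecke}

Assumption (B) is not used in this section. Let $C$ be a nonsingular projective connected curve, $\Sigma\subset C$ a nonempty finite set and $U=C\smallsetminus\Sigma$. Let $U^{(n)}$ be the $n$-th symmetric power of $U$. All morphisms given by addition of divisors will be denoted by $\add$. For a local system $E$ on $U$ put $E^{(n)}=(\add_*E^{\boxtimes n})^{\mathfrak S_n}$. If $E$ is irreducible, then $E^{(n)}[n]$ is a simple perverse sheaf.

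Fix a rational function $g$ on $C$ having odd order at some point $x_0\in U$. For a divisor $D=\sum x_i$ put $g(D)=\prod g(x_i)$. Over the open set of divisors disjoint from $\dv(g)$, the square root of $g(D)$ defines an \'etale double cover. Let $\chi_n\in\DM(U^{(n)})$ be the anti-invariant part of the direct image of $\uno$ from this cover, extended by zero. We say that $A\in\DM(U^{(n)})$ is {\it acyclic} if
$$
\Gamma_c(U^{(n)},A\otimes\chi_n)=0\; .
$$

Let $\nu:\bcY\to U$ be smooth and projective. Let $E$ be an irreducible direct summand of some $R^w\nu_*\Ql$, of rank $r$ and with trivial determinant.

\begin{proposition}
\label{hecke}
For every large $n$ there is a morphism $\beta:A'\to A''$ in $\DM(U^{(n)})$ such that $A'$ has weights $\geq0$, $A''$ has weights $\leq0$ and is acyclic, and the identity of a shift of $E^{(n)}$ factors through the realization of $\beta$.
\end{proposition}

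The proof occupies the rest of the section. Put $N=r\Sigma$. A {\it pair} $(M,m)$ consists of a vector bundle $M$ of rank $r$ on $C$ and a nowhere vanishing section $m$ of $M|_N$. Pairs form a smooth stack. Given an open substack of finite type on which the degree is constant, and a large integer $e$, we can add to each pair a basis of $H^0(M(ex_0))$. We obtain a nonsingular quasi-projective variety, which is a torsor over the substack under a general linear group. We call it a {\it chart}.

Let $T$ be a chart containing all pairs in which $M$ has a flag of subbundles with successive quotients $\Omega^{\otimes(r-1)},\dots,\Omega,\bcO$, where $\Omega$ is the canonical bundle. Write $(M_b,m_b)$ for the pair at $b\in T$. Let $Q$ classify points $b\in T$ together with bundles $M'\supset M_b$ such that $M'/M_b$ has length $n$ and is supported on $U$. The divisor of $M'/M_b$ gives a projective morphism $Q\to T\times U^{(n)}$.

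Let $R$ be a chart, with group $G$, containing all the pairs $(M',m_b)$, and let $\tilde Q\to Q$ be the induced $G$-torsor. It is locally trivial in the Zariski topology. The morphism $\tilde Q\to R$ is smooth, because $T$ is smooth over the stack of pairs and the schemes of torsion quotients of bundles on a curve are smooth. For a $G$-variety $Y$ over $R$ put
$$
\tilde Z(Y)=\tilde Q\times_RY\; ,\qquad Z(Y)=\tilde Z(Y)/G\; ,
$$
and let $\pi_Y:Z(Y)\to T\times U^{(n)}$ be the projection. If $Y$ is nonsingular and proper over $R$, then $Z(Y)$ is nonsingular and $\pi_Y$ is proper.

\begin{lemma}
\label{acyclic}
There is $n_0$ such that for all $n\geq n_0$, all $Y$ and all $b\in T$, the restriction of $\pi_{Y!}\uno$ to $\{b\}\times U^{(n)}$ is acyclic.
\end{lemma}

\begin{pf}
We must show that $\Gamma_c(Z(Y)_b,\chi_n)=0$, and we first observe that it suffices to do so on $\tilde Z(Y)_b$. Indeed, a $G$-torsor is a composition of a flag bundle, $\Gm$-torsors and affine bundles. Vanishing of $\Gamma_c$ descends along flag bundles and affine bundles. For a $\Gm$-torsor, vanishing upstairs means that its first Chern class acts invertibly on $\Gamma_c$ downstairs, and this class is nilpotent.

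Next, it suffices to prove the vanishing on the fibres of $\tilde Z(Y)_b\to Y$. Put $(M,m)=(M_b,m_b)$, and let $(M',m')$ be the pair attached to a point of $Y$. Let $N'$ be the sum of $N$ and the zeros and poles of $g$ in $U$, each taken once. The part of the fibre on which $\chi_n$ is nonzero is
$$
\Phi=\{\varphi\in\Hom(M,M')\; |\; \varphi(m)=m',\ \varphi\ \hbox{is invertible along}\ N'\}\; .
$$
On $\Phi$ the motive $\chi_n$ is defined by the square root of $g(\dv\det\varphi)$.

By the Riemann-Roch theorem, $M'$ has a line subbundle $J$ of degree at least $(\deg M+n)/r$ minus the genus of $C$. The bundle $M$ varies in a bounded family independent of $n$. So there is $n_0$ such that $H^1(M^\vee\otimes J(-N'))=0$ whenever $n\geq n_0$. Consider
$$
V=H^0(M^\vee\otimes J(x_0-N'))\subset\Hom(M,M')\; .
$$
Its elements vanish on $N'-x_0$, and it maps onto $\Hom(M_{x_0},J_{x_0})$.

Let $\varphi_0\in\Phi$ and $\varphi=\varphi_0+v$ with $v\in V$. Since $v$ has rank at most one,
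$$
u=\det\varphi/\det\varphi_0=1+\tr(\varphi_0^{-1}v)\; .
$$
The function $u$ equals $1$ on $N'-x_0$, while $u(x_0)$ is a nonconstant affine function of $v$. We have $\varphi\in\Phi$ if and only if $u(x_0)\neq0$, and then Weil reciprocity gives
$$
g(\dv\det\varphi)=g(\dv\det\varphi_0)\cdot u(x_0)^{\ord_{x_0}(g)}\; .
$$
The exponent is odd. Thus each nonempty fibre of $\Phi\to\Hom(M,M')/V$ is the product of $\Gm$ and an affine space, and $\chi_n$ comes from the nontrivial double cover of $\Gm$. Multiplication by $-1$ acts trivially on $\Gamma_c(\Gm,\uno)$, so $\Gamma_c$ of $\chi_n$ vanishes on this fibre.
\end{pf}

We now show that $E^{(n)}$ occurs in the cohomology of some $Z(Y)$. Take a reduction of our data over a finite field $k$. The sheaf $E$ is geometrically irreducible and tame along $\Sigma$. After a constant twist its determinant is trivial over $k$. By Lafforgue's theorem, \cite[VI.9 and VII.5]{Lafforgue}, it corresponds to a cuspidal automorphic representation of $\GL_r$ over $k(C)$ with trivial central character. At $x\in U$ this representation is unramified, and its Satake parameters are the eigenvalues of $\Fr_x$ on $E$. At $x\in\Sigma$ its conductor is that of $E$, so is at most $r$.

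Let $\phi_k$ be the product of the essential vectors, \cite{JPSS}. It is invariant under the group $K_1(N)$ of integral matrices with last row $(0,\dots,0,1)$ modulo $N$. Its local Whittaker functions $W_x$, taken for unramified additive characters, equal $1$ at the identity. To an adelic matrix $(a_x)$ attach the bundle $M$ of row vectors $v$ such that $va_x$ is integral, and the section $m$ given by the last row of $a_x^{-1}$. This makes $\phi_k$ a function on pairs over $k$. It has three properties which we shall use.

First, it is a Hecke eigenfunction. For a reduced divisor $D\in U^{(n)}(k)$,
\begin{equation}
\label{eigen}
\sum_{M'\supset M,\; M'/M\simeq\bcO_D}\phi_k(M',m)=|k|^{n(r-1)/2}\;\tr(\Fr_D,E^{(n)})\;\phi_k(M,m)\; .
\end{equation}

Second, $\phi_k$ is not identically zero on $T(k)$. Indeed, its first Whittaker coefficient is nonzero, and this coefficient is a linear combination of its values on iterated extensions of $\Omega^{\otimes(r-1)},\dots,\Omega,\bcO$.

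Third, it has a Fourier expansion, \cite{Shalika}. Let $M_1\subset M$ be a line subbundle such that $M_1|_N$ is generated by $m$. Then
\begin{equation}
\label{fourier}
\phi_k(M,m)=\sum_{M_\bullet}\;\sum_{t_1,\dots,t_{r-1}}\psi\Big(\sum_i\langle t_i,e_i\rangle\Big)\prod_xW_x(\lambda(x))\; .
\end{equation}
Here $\psi$ is a nontrivial additive character of $k$, and $M_\bullet$ runs over the complete flags of subbundles starting with $M_1$. If $J_i=M_i/M_{i-1}$, then $e_i\in\Ext^1(J_{i+1},J_i)$ is the extension class, and $t_i$ runs over the nonzero elements of the dual space $\Hom(J_i,J_{i+1}\otimes\Omega)$. The partition $\lambda(x)$ has $\ord_x(t_i)$ columns of length $r-i$, and $W_x(\lambda)$ is the value of $W_x$ at a diagonal matrix with valuations $\lambda$.

To see that (\ref{fourier}) is the usual expansion, note that the choice of $M_1$ allows us to take $(a_x)$ in the mirabolic subgroup, up to the centre and $K_1(N)$. The rational points of that subgroup modulo upper unitriangular matrices correspond to flags $M_\bullet$ with nonzero rational $t_i$. Since $K_1(N)$ contains the integral points of the mirabolic subgroup, the Iwasawa decomposition gives the displayed term at all places, including those of $\Sigma$. The term vanishes unless the $t_i$ are regular.

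By Shintani's formula, \cite{Shintani}, the product of the factors with $x\in U$ is
\begin{equation}
\label{schur}
\prod_{x\in U}\tr(\Fr_x,S_{\lambda(x)}E)
\end{equation}
times a power of $|k|$ depending only on the degrees of the divisors $\dv(t_i)|_U$. Here $S_\lambda$ is the Schur functor. We need no information on the factors with $x\in\Sigma$.

\begin{lemma}
\label{geometric}
For any chart $R$, with group $G$, there are finitely many nonsingular complex $G$-varieties $q_a:B_a\to R$, smooth projective $G$-morphisms $\nu_a:Y_a\to B_a$, and local systems $\bcL_a$, each a direct summand of some $R^j\nu_{a*}\Ql$, with the following property. After reduction, for every finite extension $k$ of the field of definition, the function $\phi_k$ on $R(k)$ is a linear combination of the trace functions of the complexes $q_{a!}\bcL_a$.
\end{lemma}

\begin{pf}
For large $e$, the sections $s\in H^0(M(ex_0))$ with $s|_N=m$ form an affine bundle over $R$. Each of them spans a line subbundle $M_1$ of degree at least $-e$, to which (\ref{fourier}) applies. Let $B$ classify a point of $R$, a complete flag $M_\bullet$, such a section $s$ lying in $M_1(ex_0)$, and nonzero maps $t_1,\dots,t_{r-1}$, each up to a scalar. The existence of $t_i$ gives $\deg J_{i+1}\geq\deg J_i-\deg\Omega$. So the degrees of the $J_i$ are bounded below, and their sum is fixed. Hence $B$ is a $G$-scheme of finite type over $R$.

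The {\it type} of a point of $B$ consists of the degrees of the $J_i$, the partitions $\lambda(x)$ for $x\in\Sigma$, the unordered list of nonempty partitions $\lambda(x)$ at geometric points $x\in U$, and the set of $i$ with $\langle t_i,e_i\rangle=0$. Divide $B$ into finitely many nonsingular $G$-stable strata $B_a$ of constant type, over which the orderings of the points $x\in U$ with $\lambda(x)\neq\emptyset$ form a finite \'etale cover. Let $\bcL_a$ be the local system with fibre $\bigotimes_{x\in U}S_{\lambda(x)}E_x$. Let $Y_a$ be the family, over the cover of orderings, with fibre $\prod_x\bcY_x^{|\lambda(x)|}$. By the K\"unneth formula, $\bcL_a$ is a direct summand of some $R^j\nu_{a*}\Ql$. Its trace function is (\ref{schur}).

Now sum (\ref{fourier}) over all $s$. The left side is multiplied by a fixed power of $|k|$. On the right, summation over the scalar multiples of $t_i$ replaces $\psi(\langle t_i,e_i\rangle)$ by $|k|-1$ or by $-1$, according as $\langle t_i,e_i\rangle$ vanishes or not. What is left is the sum of (\ref{schur}) over the $k$-points of a fibre of $B\to R$, with coefficients depending only on $k$ and the type.
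\end{pf}

\par\noindent{\em Proof of Proposition \ref{hecke}}. Let $n\geq n_0$, and apply Lemma \ref{geometric} to $R$. By equivariant completion, \cite{Sumihiro}, and equivariant resolution, each $Y_a$ is the complement of a $G$-stable divisor with simple normal crossings in a nonsingular $G$-variety proper over $R$. Let $Y$ run over these varieties and the intersections of their boundary components. Let $\bcP$ be the finite set of simple perverse constituents of the complexes $\pi_{Y*}\Ql$ on $T\times U^{(n)}$.

The complexes whose constituents lie in $\bcP$ are stable under cones and direct summands. By excision they include $\pi_{Y_a!}\Ql$. As $G$ is connected, they also include the direct image with compact supports of $\Ql$ from $\tilde Z(Y_a)$. Hence they include its direct summand, up to shift,
$$
\bcK_a=\big(\tilde Z(B_a)\to T\times U^{(n)}\big)_!\,\bcL_a\; .
$$
Apply Lemma \ref{geometric} also to $T$, and let $P_1,\dots,P_s$ be the distinct simple perverse constituents of the resulting complexes on $T$. We claim that
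\begin{equation}
\label{occurs}
P_j\boxtimes E^{(n)}[n]\in\bcP\quad\hbox{for some } j\; .
\end{equation}

Take a reduction over which all these simple perverse sheaves are defined, and restrict to the open set where the divisor is reduced. Over a sufficiently large $k$, the trace functions of finitely many pure, geometrically simple, geometrically non-isomorphic perverse sheaves are linearly independent. Indeed, in a linear relation consider a support of maximal dimension. On a dense open subset of it the sheaves involved are either zero or shifted irreducible local systems, and the normalized trace functions of the latter are asymptotically orthonormal by \cite{WeilII}. Moreover, if the geometric constituents of a complex belong to such a set, then its trace function is a linear combination of theirs.

The left side of (\ref{eigen}), as a function of $(b,D)$, is $|G(k)|^{-1}$ times the sum of $\phi_k$ over the $k$-points of a fibre of $\tilde Q\to T\times U^{(n)}$. By Lemma \ref{geometric} and the trace formula, it is a linear combination of the trace functions of the $\bcK_a$, and so of the members of $\bcP$. The right side is a linear combination of the trace functions of the $P_j\boxtimes E^{(n)}[n]$. Its coefficients are not all zero, because $\phi_k\neq0$ on $T(k)$. This proves (\ref{occurs}) on the open set, and hence everywhere, the sheaves being simple.

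By the decomposition theorem, \cite{BBD}, a shift of $P_j\boxtimes E^{(n)}$ is a direct summand of $\pi_{Y*}\Ql$ for some $Y$. Let $T'\subset T$ be a general linear section whose codimension is the dimension of the support of $P_j$. Then $P_j|_{T'}$ is a nonzero complex with finite support. Choose a point $b$ in this support. By Bertini's theorem $Z(Y)\times_TT'$ is nonsingular, so the restriction $A$ of $\pi_{Y*}\uno$ to $T'\times U^{(n)}$ is pure. Let $i$ be the embedding of $\{b\}\times U^{(n)}$, and let $\beta$ be the canonical morphism
$$
\beta:i^!A\longrightarrow i^*A\; .
$$
The weights are as required, and $i^*A$ is acyclic by Lemma \ref{acyclic}. The realization of $A$ has a shift of $i_*E^{(n)}$ as a direct summand, and on this summand $i^!\to i^*$ is an isomorphism.\hfill$\square$

\section{Twisted motives over a curve}

\begin{lemma}
\label{splitting}
Assume (B). Let $F\in\DM(S)$ be a pure object whose stalks at closed points are finite-dimensional Chow motives. Let $\beta:A'\to A''$ be a morphism from an object of weights $\geq0$ to an object of weights $\leq0$. Suppose that the identity of the $\Ql$-realization of $F$ is a sum of endomorphisms factoring through shifts of the realization of $\beta$. Then $F$ is a direct summand of $A''\otimes p^*\bcH$ for some motive $\bcH$ over $\CC$.
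\end{lemma}

\begin{pf}
The motives
$$
\bcH'=p_*\iHom(F,A')\; ,\quad\bcH=p_*\iHom(A'',F)\; ,\quad\bcE=p_*\iHom(F,F)
$$
have weights $\geq0$. Composition through $\beta$ gives $c:\bcH'\otimes\bcH\to\bcE$, and $\id_F$ gives $\epsilon:\uno\to\bcE$. By hypothesis the class $[\epsilon]\in H^0(\bcE)$ lies in the image of $H^0(c)$ over $\Ql$, and therefore over $\QQ$.

Choose pure covers $N\to\bcH'\otimes\bcH$ and $N_0\to\bcE$, and a pure cover $N_1$ of the fibre of $N_0\to\bcE$. A morphism from a pure object to $\bcE$ lifts to $N_0$. So we get lifts $N\to N_0$ of $c$ and $\epsilon_0:\uno\to N_0$ of $\epsilon$. A pure cover maps onto the weight $0$ part of $H^0$, and morphisms of mixed Hodge structures are strict. It follows that $[\epsilon]$ comes from $H^0(N)$, and that the kernel of $H^0(N_0)\to H^0(\bcE)$ is the image of $H^0(N_1)$. Thus the algebraic class $[\epsilon_0]$ lies in the image of the morphism of Chow motives $N\oplus N_1\to N_0$. By (B) it is the image of an algebraic class. The first component of this class gives a morphism $\gamma:\uno\to\bcH'\otimes\bcH$ with $[c\circ\gamma]=[\epsilon]$.

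The endomorphism of $F$ corresponding to $c\circ\gamma$ is the composition
$$
F\stackrel{\gamma}{\longrightarrow}F\otimes p^*(\bcH'\otimes\bcH)\longrightarrow A'\otimes p^*\bcH\stackrel{\beta}{\longrightarrow}A''\otimes p^*\bcH\longrightarrow F\; .
$$
Its realization is the identity. By Kimura's nilpotence theorem it is invertible on each closed stalk. Hence its cone is zero.
\end{pf}

For a motive $M$ and an integer $w$, let $S^n_wM$ be the image of the projector $\frac1{n!}\sum_\sigma\sgn(\sigma)^w\sigma$ on $M^{\otimes n}$. We keep $U$, $g$ and $\nu:\bcY\to U$ from Section \ref{s-hecke}.

\begin{theorem}
\label{curve}
Assume (B). Let $F$ be a direct summand of $\nu_*\uno$ whose realization is concentrated in one degree $w$ and whose closed stalks are finite-dimensional. Then $S^n_w\,\Gamma_c(U,F\otimes\chi_1)=0$ for all large $n$.
\end{theorem}

\begin{pf}
Let $E[-w]$ be the $\Ql$-realization of $F$. We may replace $U$ by a connected finite \'etale cover, since the old motive is a direct summand of the new one and $g$ still has odd order above $x_0$. By \cite[Section 4.2]{HodgeII} we may therefore assume that the algebraic monodromy group of $E$ is connected and semisimple. Then $E=\bigoplus_iE_i$, where each $E_i$ is irreducible with trivial determinant. Choose $n_i$ and $\beta_i:A'_i\to A''_i$ on $U^{(n_i)}$ for $E_i$ by Proposition \ref{hecke}, and let $n\geq\sum n_i$. Put
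$$
\beta=\bigoplus_i\add_*\big(\beta_i\boxtimes\id_{F^{\boxtimes(n-n_i)}}\big):A'\longrightarrow A''\; .
$$
As $\add$ is finite and $F$ is a summand of $\nu_*\uno$, the object $A'$ has weights $\geq0$ and $A''$ has weights $\leq0$. Since $g(D+D')=g(D)g(D')$, the K\"unneth formula shows that $A''$ is acyclic.

Let $F^{(n)}$ be the image of $\frac1{n!}\sum\sgn(\sigma)^w\sigma$ on $\add_*F^{\boxtimes n}$. It is pure, its closed stalks are finite-dimensional, and its realization is $E^{(n)}[-nw]$. The sheaf $E^{(n)}$ is the sum of the sheaves $\add_*(\boxtimes_iE_i^{(m_i)})$ with $\sum m_i=n$. In each of them $m_i\geq n_i$ for some $i$, and then it is a direct summand of $\add_*(E_i^{(n_i)}\boxtimes E^{\boxtimes(n-n_i)})$. So Lemma \ref{splitting} applies, and $F^{(n)}$ is a direct summand of $A''\otimes p^*\bcH$. By the projection formula it is acyclic. This is the assertion, because
$$
\Gamma_c(U^{(n)},F^{(n)}\otimes\chi_n)=S^n_w\,\Gamma_c(U,F\otimes\chi_1)\; .
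$$
\end{pf}

\section{The relation modulo a hyperplane class}

Theorem \ref{curve} gives relations on open subsets. The next lemma, a form of the spreading argument of \cite{VoisinCI}, describes the error on the boundary.

\begin{lemma}
\label{generic}
Let $X$ and $Z$ be nonsingular projective varieties over a field $k$, and let $V$ be a space of sections of a line bundle $H$ on $X$, with nowhere dense base locus $B$. Let $K$ be a purely transcendental extension of $k(V)$, and let $Y\subset X_K$ be the divisor of the generic section. Then every cycle on $(X\times Z)_K$ supported on $Y\times Z$ is rationally equivalent to the sum of a multiple of $c_1(H)$ and a cycle supported on $B\times Z$.
\end{lemma}

\begin{pf}
Over $X\smallsetminus B$ the incidence variety $\{(s,x)\,|\,s(x)=0\}$ is a vector bundle. Pull-back to a vector bundle, restriction to a generic fibre and purely transcendental extension are all surjective on Chow groups. Hence, modulo cycles on $B\times Z$, every class on $Y\times Z$ is the restriction of a class $\gamma$ on $X\times Z$. The push-forward of this restriction is $c_1(H)\cdot\gamma$.
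\end{pf}

\begin{theorem}
\label{double}
Assume (B). Let $X'\to X$ be a double cover of nonsingular projective varieties of dimension $d$, branched along a nonsingular ample divisor $D$. Let $\tau$ be the covering involution and $e=\frac12(1-\tau)$. Then $\kappa_n\circ e^{\otimes n}=0$ on $X'^{\,2n}$ for all large $n$. In particular, the motive $(X',e)$ is finite-dimensional.
\end{theorem}

\begin{pf}
We use induction on $d$, the case $d=0$ being trivial. We may assume that $X$ is connected. Put $\kappa_n^\sharp=\kappa_n\circ e^{\otimes n}$. Let $H$ be the square of a very ample multiple of $\bcO(D)$, and let $V=H^0(X,H)$. Choose a countable algebraically closed field $k_0$ over which everything is defined, and a pair $(s_0,s_1)\in V\times V$ generic over $k_0$.

Let $U\subset\AF^1$ be the set of $t$ such that the divisor $Y_t=\{s_1=ts_0\}$ is nonsingular and transversal to $D$. The preimages $Y'_t\subset X'$ form a smooth projective family $\nu:\bcY\to U$. Let $F$ be the image of $e$ on $\nu_*\uno$. Its closed stalks are finite-dimensional by induction. The anti-invariant cohomology of $Y'_t$ is the cohomology, with or without compact supports, of a local system on the affine variety $Y_t\smallsetminus D$. So it is concentrated in degree $d-1$.

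Consider the varieties
$$
\bcY_\varepsilon=\{(y,z)\in\bcY\times\Gm\; |\; z^2=1-\varepsilon\,\nu(y)\}\; ,
$$
which form a smooth family over the $\varepsilon$-line. Let $e'$ be the anti-invariant projector for $z\mapsto-z$. If $1/\varepsilon\in U$, then Theorem \ref{curve}, with $g=1-\varepsilon t$, says that $\kappa_n\circ(ee')^{\otimes n}$ acts as zero on $\Gamma_c(\bcY_\varepsilon^n,\uno)$ for large $n$. For any nonsingular variety $W$ we have $\Hom(p_!\uno,p_*\uno)=CH^{\dim W}(W\times W)$, and composition with $p_!\uno\to p_*\uno$ takes the action of an automorphism to the class of its graph. Hence $\kappa_n\circ(ee')^{\otimes n}=0$ in $CH^*(\bcY_\varepsilon^{2n})$.

One value of $n$ serves for uncountably many $\varepsilon$, and so for $\varepsilon=0$ by (S). But $\bcY_0$ consists of two copies of $\bcY$. Restricting to one of them in each factor, we find that $\kappa_n^\sharp$ vanishes on $\bcY^{2n}$. Therefore it vanishes on $O^{2n}$, where $O\subset X'$ is the complement of the divisor $\{s_0=0\}$ and of the finitely many $Y'_t$ with $t\in\AF^1\smallsetminus U$. This vanishing holds already over $K=k_0(V\times V)$. Thus, over $K$, the class $\kappa_n^\sharp$ is a sum of cycles on each of which one coordinate lies in $X'\smallsetminus O$.

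All the removed divisors are generic in the sense of Lemma \ref{generic}. This is clear for $\{s_0=0\}$. For the others, let $P$ be either $X$ or a component of $D$. For $x\in P$ let $V_x\subset V$ consist of the sections whose restriction to $P$ vanishes at $x$ together with its differential. It has codimension $\dim P+1$. Its only base point is $x$, because $H$ is the square of a very ample bundle. The irreducible variety
$$
I_P=\{(x,s,s_0,t)\; |\; x\in P,\ s\in V_x,\ s_0\in V,\ t\in\AF^1\}
$$
has dimension $2\dim V$ and maps to $V\times V$ by $(s_0,\,s+ts_0)$. If this map is dominant, then $k_0(I_P)$ is finite over $K$. It is also purely transcendental over $k_0(P)(V_x)$, where $x$ is the generic point of $P$, and $s$ is the generic element of $V_x$. The images of the divisors $\{s=0\}$ over these fields cover all $Y'_t$ with $t\notin U$.

Finite surjective morphisms are surjective on Chow groups. So we can apply Lemma \ref{generic} over each of these fields, push forward to $K$, and extend scalars to $\CC$. We obtain
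$$
\kappa_n^\sharp=\sum_{i=1}^{2n}\big({\rm pr}_i^*c_1(H)\cdot\gamma_i+\delta_i\big)\; ,
$$
where $\delta_i$ is a sum of external products of a point in the $i$-th factor with a cycle on the other factors. Apply $e$ to each of the $2n$ factors. This does not change $\kappa_n^\sharp$. It kills the terms containing $c_1(H)$, because on $X'$ this class is proportional to the ramification divisor, which $\tau$ fixes pointwise. It replaces a point $x$ by $\frac12(x-\tau x)$, which is algebraically trivial. Hence the projector $\kappa_n^\sharp/n!$ is algebraically trivial, so nilpotent, so zero. The vanishing for one $n$ implies it for all larger $n$.
\end{pf}

\begin{theorem}
\label{main}
Assume (B). Let $X$ be a nonsingular projective variety of dimension $d$, let $h$ be an ample class, and let $h_i$ be its pull-back from the $i$-th factor of $X^{2n}$. Then for all large $n$ there are classes $\gamma_i\in CH^{nd-1}(X^{2n})$ such that
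$$
\kappa_n=h_1\cdot\gamma_1+\dots+h_{2n}\cdot\gamma_{2n}\; .
$$
\end{theorem}

\begin{pf}
We may assume that $h=c_1(H)$ with $H$ very ample, and that $X$ and $H$ are defined over a countable field $k_0$. Let $s_0\in V=H^0(X,H)$ be generic over $k_0$, let $O=\{s_0\neq0\}$, and let $s$ be a section of $H^{\otimes2}$ with nonsingular divisor. The varieties
$$
O_\varepsilon=\{(x,z)\in O\times\Gm\; |\; z^2=1-\varepsilon\,s(x)/s_0(x)^2\}
$$
form a smooth family over the $\varepsilon$-line. For all but finitely many $\varepsilon$ the divisor of $s_0^2-\varepsilon s$ is nonsingular, and $O_\varepsilon$ is open in the double cover branched along it. By Theorem \ref{double} and (S), for all large $n$ the class $\kappa_n\circ e^{\otimes n}$ vanishes on $O_0^{2n}$. Since $O_0$ consists of two copies of $O$, the class $\kappa_n$ vanishes on $O^{2n}$. This holds already over $k_0(V)$. So $\kappa_n$ is a sum of cycles on each of which one coordinate lies in the generic hyperplane section. Lemma \ref{generic}, with empty base locus, finishes the proof.
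\end{pf}

\section{The action of correspondences on $0$-cycles}

Let $L=\Delta_*(h)$ be the correspondence of multiplication by $h$. For a correspondence $f\in CH^d(X\times X)$ we have $f\circ L=h_1\cdot f$ and $L\circ f=h_2\cdot f$.

\begin{theorem}
\label{killed}
Assume (B). Let $f\in CH^d(X\times X)$ be such that $f\circ L$ and $L\circ f$ are smash-nilpotent. If $f$ is a projector, then the motive $(X,f)$ is finite-dimensional. If $f$ is homologically trivial, then $f$ is nilpotent.
\end{theorem}

\begin{pf}
Compose the relation of Theorem \ref{main} with $f^{\otimes n}$ on both sides. Each term on the right is then a composition in which one member has $L\circ f$ or $f\circ L$ as a tensor factor. Since $\kappa_n$ commutes with $f^{\otimes n}$, the class $\kappa_n\circ(f^2)^{\otimes n}$ is smash-nilpotent.

If $f$ is a projector, this class is $n!$ times a projector, and so it is zero. Then $(X,f)$ is even or odd, according to the parity of $d$.

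If $f$ is homologically trivial, take the partial trace over $n-1$ factors, as in \cite{Kimura}. A permutation with more than one cycle contributes a multiple of the trace of a positive power of $f$, which is zero. The $n$-cycles all have the same sign, and together they contribute $\pm(n-1)!\,f^{2n}$. So $f^{2n}$ is smash-nilpotent, and $f$ is nilpotent.
\end{pf}

\begin{corollary}
\label{triple}
Assume (B). Suppose there is $\Lambda\in CH^{d-1}(X\times X)$ such that $L$, $[L,\Lambda]$ and $\Lambda$ form an $\mathfrak{sl}_2$-triple modulo rational equivalence. Then $\goh(X)$ is finite-dimensional.
\end{corollary}

\begin{pf}
Since $L^{d+1}=0$, the enveloping algebra of $\mathfrak{sl}_2$ acts through the product of the endomorphism algebras of its irreducible representations of dimension at most $d+1$. This gives a decomposition $\goh(X)=\bigoplus_{j\leq d}M_j\otimes\goh(\PR^j)$, in which $\mathfrak{sl}_2$ acts on the second factors by the standard triples. On $X\times\PR^j$ the tensor product triple has as its Lefschetz operator the multiplication by an ample class. The projector onto the invariants is a polynomial in the Casimir element, and is annihilated by this operator on both sides. Its image is $M_j\otimes\Le^j$, which is finite-dimensional by Theorem \ref{killed}.
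\end{pf}

Such a triple is expected to exist on every hyperk\"ahler variety; see \cite{Oberdieck} for Hilbert schemes of $K3$-surfaces.

Let now $S$ be any nonsingular projective surface, and let $T(S)$ be its Albanese kernel. The integral Albanese kernel is torsion free by Roitman's theorem, \cite{Roitman}, so the nilpotence statements below hold for it as well. By \cite{KMP} there is a symmetric projector $\ptr$ with the following properties. It projects $CH^2(S)$ onto $T(S)$, and it kills $CH^0(S)$ and $CH^1(S)$. The motive $\got=(S,\ptr)$ realizes to the transcendental part of $H^2(S,\QQ)$, and its complement in $\goh(S)$ is finite-dimensional. If a correspondence $\Gamma$ kills $H^{2,0}(S)$, then $\ptr\circ\Gamma\circ\ptr$ is homologically trivial, since the transcendental part is the smallest Hodge substructure containing $H^{2,0}(S)$. It acts on $T(S)$ as $\Gamma$ does.

For an ample class $h$ consider the homologically trivial $1$-cycle
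$$
z_h=h_2\cdot\ptr\in CH_1(S\times S)\; .
$$

\begin{theorem}
\label{surfaces}
Assume (B). For every nonsingular projective surface $S$ and every ample class $h$, the motive $\goh(S)$ is finite-dimensional if and only if $z_h$ is smash-nilpotent. In that case every correspondence $\Gamma\in CH^2(S\times S)$ which kills $H^{2,0}(S)$ acts nilpotently on $T(S)$.
\end{theorem}

\begin{pf}
We have $z_h=L\circ\ptr$, and its transpose is $\ptr\circ L$. So, if $z_h$ is smash-nilpotent, $\got$ is finite-dimensional by Theorem \ref{killed}.

Conversely, if $\got$ is finite-dimensional, it is even. Let $j:C\to S$ be a nonsingular curve whose class is a multiple of $h$. Then $z_h$ is proportional to $j_*\circ j^*\circ\ptr$, and so factors through
$$
j^*:\got\longrightarrow\goh(C)=\uno\oplus\goh^1(C)\oplus\Le\; .
$$
The first component is a $0$-cycle of degree zero on $S$. The second is a morphism from an even to an odd motive. The third is a divisor class fixed by $\ptr$, which is zero. All three are smash-nilpotent.

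The last assertion is Kimura's nilpotence theorem for $\ptr\circ\Gamma\circ\ptr$.
\end{pf}

\begin{theorem}
\label{onecurve}
Assume (B). Let $S$ be a nonsingular projective surface with $q=0$, and let $C_1,\dots,C_m$ be irreducible curves on $S$, with arbitrary singularities, some linear combination of which is ample.

{\rm (i)} Let $\Gamma\in CH^2(S\times S)$ kill $H^{2,0}(S)$. Suppose that $\Gamma$ and its transpose kill the class $x-y$ whenever $x$ and $y$ lie on the same curve $C_i$. Then $\Gamma$ acts nilpotently on all $0$-cycles of degree zero on $S$.

{\rm (ii)} If any two points on the same curve $C_i$ are rationally equivalent on $S$, for example if the $C_i$ are rational, then $\goh(S)$ is finite-dimensional.
\end{theorem}

\begin{pf}
Put $f=\ptr\circ\Gamma\circ\ptr$ in case (i), and $f=\ptr$ in case (ii). Let $j_i:\tilde C_i\to S$ be the normalization of $C_i$, and let $\theta_i=f\circ j_{i*}\in CH^2(\tilde C_i\times S)$. By hypothesis, $\theta_i$ sends all points of $\tilde C_i$ to the same class $a_i\in T(S)$. By \cite{BS}, the difference $\theta_i-\tilde C_i\times a_i$ is a sum of cycles of the form $x\times D$, with $D$ a divisor on $S$. Applying $\ptr$ to the second factor fixes this difference and kills each $x\times D$. So $\theta_i=\tilde C_i\times a_i$ is algebraically trivial.

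If $h=\sum r_iC_i$ is ample, then $L=\sum r_i\,j_{i*}\circ j_i^*$. Hence $f\circ L=\sum r_i\,\theta_i\circ j_i^*$ is algebraically trivial. The same argument for the transpose of $f$ shows that $L\circ f$ is algebraically trivial. Both assertions now follow from Theorem \ref{killed}.
\end{pf}

\begin{remark}
{\rm A projective $K3$-surface carries an ample divisor with rational components, see \cite{BV}. So, under (B), Theorem \ref{onecurve} applies to every correspondence which kills its symplectic form. A nilpotent projector is zero, so for the projector $\frac12(1-\tau)$ of a Nikulin involution the conclusion is the identity action proved unconditionally in \cite{GT} and \cite{VoisinInv}.}
\end{remark}

\begin{remark}
{\rm Voevodsky's conjecture, \cite{Voevodsky}, predicts that $z_h$ is always smash-nilpotent. We have not been able to deduce this from (B). By Theorem \ref{surfaces}, the Lefschetz standard conjecture and Voevodsky's conjecture for $1$-cycles together imply finite-dimensionality, and Bloch's conjecture up to nilpotence for all self-correspondences, on every complex surface.}
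\end{remark}

\end{document}
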